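\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ov}{\overline}

\title[Entire curves and the core]{Entire curves and the core of quasi-projective varieties with big fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Campana conjectured that a variety contains a dense entire curve if and only if it is special, and that in general its entire curves are governed by its core fibration. We study this conjecture for smooth complex quasi-projective varieties $X$ with big fundamental group.

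Firstly, we prove the existence half, with no linearity assumption on $\pi_1(X)$. If $X$ is special, then it satisfies Runge approximation and jet interpolation by entire curves, so it contains a dense entire curve. If $X$ is not of log general type, then an entire curve passes through its very general point.

Secondly, we prove both halves when $\pi_1(X)$ has a big reductive representation. Outside a proper Zariski closed subset every entire curve lies in a fiber of the core, and a very general fiber is the closure of one entire curve. In particular, such a variety is special if and only if it is $h$-special.
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

\subsection{Special varieties and entire curves}
The Green--Griffiths--Lang conjecture concerns varieties of log general type. Campana \cite{Cam04,Cam11} proposed a description of the entire curves on an arbitrary smooth quasi-projective variety $X$. He constructed a canonical fibration $c:X\dashrightarrow C$, the \emph{core}, whose fibers are \emph{special} and whose orbifold base is of general type (see \S\ref{sec:special}). His conjecture has two halves: special varieties contain dense entire curves, and $c$ contracts all entire curves outside a proper Zariski closed subset. When $c$ is birational, the second half is the Green--Griffiths--Lang conjecture.

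Cadorel, Deng and Yamanoi \cite{CDY} proved the Green--Griffiths--Lang conjecture when $\pi_1(X)$ has a big reductive representation. They introduced \emph{$h$-special} varieties, defined by chains of entire curves. They showed that special and $h$-special varieties obey the same restrictions on linear representations, and asked whether the two classes coincide.

Our first theorem goes from specialness to entire curves. It needs no representation.

\begin{dfn}\label{def:runge}
An \emph{interpolation problem} $(K,E,k,f)$ in a complex manifold $M$ consists of a closed disc $K\subset\bC$, a closed discrete set $E\subset\bC$, a function $k:E\to\mathbb Z_{>0}$, and a holomorphic map $f$ from a neighborhood of $K\cup E$ to $M$. A \emph{solution} is a sequence of holomorphic maps $f_j:\bC\to M$ converging to $f$ uniformly on $K$, such that $f_j$ agrees with $f$ to order $k(e)$ at every $e\in E$. We say that $M$ has the \emph{Runge property} if every interpolation problem has a solution.
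\end{dfn}

This is the Oka-1 property of Alarc\'on and Forstneri\v c \cite{AF}, restricted to the source $\bC$ and to discs $K$.

\begin{thmx}[=Theorem \ref{thm:runge}]\label{A}
Let $X$ be a smooth quasi-projective variety with big fundamental group. If $X$ is special, then $X$ has the Runge property. In particular, every countable subset of $X$ lies on an entire curve, $X$ is $h$-special, and the Kobayashi pseudodistance of $X$ vanishes.
\end{thmx}

For projective $X$ the varieties in Theorem \ref{A} are birational to abelian varieties up to an \'etale cover. The open case is much richer: $\pi_1(X)$ need not be virtually abelian \cite{CDY}, and $\bar\kappa(X)$ can be as large as $\dim X-1$ (Example \ref{ex}). One cannot replace entire curves by dominant maps from $\bC^n$, by the examples of Wu and Zhou \cite{WZ}.

Theorem \ref{A} removes the representation from one direction of \cite[Theorem C]{CDY}.

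\begin{corx}\label{B}
Let $X$ be a smooth quasi-projective variety with big fundamental group. If $X$ is not of log general type, then a very general point of $X$ lies on a non-constant entire curve. Hence, if $X$ is pseudo Brody or pseudo Picard hyperbolic, it is of log general type.
\end{corx}

\subsection{Entire curves and the core}
In the setting of \cite{CDY} we obtain both halves of Campana's conjecture.

\begin{thmx}\label{C}
Let $X$ be a smooth quasi-projective variety with a big reductive representation $\varrho:\pi_1(X)\to\mathrm{GL}_N(\bC)$. Let $c:X\dashrightarrow C$ be its core, with $C$ projective.
\begin{enumerate}
\item[(i)] There is a proper Zariski closed subset $\Xi\subset X$, containing the indeterminacy locus of $c$, with the following property. If $f:\bD^*\to X$ is holomorphic and $f(\bD^*)\not\subset\Xi$, then $c\circ f$ extends holomorphically to $\bD$. In particular, $c$ is constant on every entire curve not contained in $\Xi$.
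\item[(ii)] On a modification of $X$ where $c$ is a morphism, a very general fiber of $c$ has the Runge property, and so contains a dense entire curve.
\end{enumerate}
\end{thmx}

Thus the core, which is defined algebraically, can be read off from the entire curves. We also get an answer to the question of \cite{CDY} for these varieties, and a Bloch--Ochiai theorem with a converse.

\begin{corx}\label{D}
Let $X$ and $\varrho$ be as in Theorem \ref{C}. The following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is special;
\item[(b)] $X$ has the Runge property;
\item[(c)] $X$ contains a dense entire curve;
\item[(d)] $X$ contains a Zariski dense entire curve;
\item[(e)] $X$ is $h$-special.
\end{enumerate}
These properties are preserved under conjugation by $\mathrm{Aut}(\bC/\mathbb Q)$. If $\varrho$ is large, then the Zariski closures of entire curves in $X$ are exactly the closed subvarieties with special desingularization.
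\end{corx}

\begin{rem}
Dense entire curves are known to exist in rationally connected projective manifolds \cite{CW} and in K3 surfaces \cite{OAIb}. In \cite{CDY} a Weierstrass product gives a Zariski dense entire curve in one special surface with $\bar\kappa=1$; that example is the model for our construction. On the hyperbolic side, the Green--Griffiths--Lang conjecture has recently been announced for surfaces \cite{Sur}. Theorem \ref{C}(i) rests on the truncated second main theorem of \cite{CDY}, which goes back to Noguchi, Winkelmann and Yamanoi \cite{NWY} and to \cite{Yam}. We prove no new estimate in Nevanlinna theory.
\end{rem}

\subsection{A local lifting theorem}
A \emph{torus torsor} will mean a principal bundle under an algebraic torus over an abelian variety. Semi-abelian varieties are examples. The main step towards Theorem \ref{A} holds for all special varieties, whatever their fundamental group.

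\begin{thmx}[$\subset$Theorem \ref{thm:lift}]\label{E}
Let $p:X\to Q$ be a dominant morphism from a special smooth quasi-projective variety to a torus torsor. For every interpolation problem $(K,E,k,f)$ in $X$, the problem $(K,E,k,p\circ f)$ has a solution by entire curves in $Q$ which lift to $X$ near every point of $\bC$.
\end{thmx}

The difficulty is that $p$ may miss a divisor of $Q$, or have multiple fibers over it. A general entire curve in $Q$ then has no local lift where it meets this divisor. We show that specialness makes the divisor invariant under a commutative group, and we build the curve one quotient at a time. The idea of dividing successively by stabilizers comes from the proof of $\pi_1$-exactness of the quasi-Albanese morphism in \cite{CDY}.

\subsection{Structure of the paper and what remains open}
In \S\ref{sec:pre} we state the results that we quote. In \S\ref{sec:div} we construct the invariance group, and in \S\ref{sec:lift} we prove Theorem \ref{E}. Theorem \ref{A} and Corollary \ref{B} are proved in \S\ref{sec:A}. Theorem \ref{C} and Corollary \ref{D} are proved in \S\ref{sec:core}.

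For arbitrary fundamental groups, Theorem \ref{A} uses the recent preprint of Jiang and Li \cite{JL}, which extends the abelianity theorem \cite{OAIa} and the linear results of \cite{CDY,CDHP}. Theorems \ref{C} and \ref{E} and Corollary \ref{D} do not depend on \cite{JL}. We do not prove the existence half for varieties with small fundamental group, nor the degeneracy half without a reductive representation.

\subsection*{Convention and notation}
Varieties are complex and irreducible. A \emph{modification} is a projective birational morphism from a smooth variety. A \emph{fibration} is a dominant rational map with irreducible general fibers. Two germs \emph{agree to order $k$} at $e$ if they differ by $O((z-e)^k)$ in local coordinates. A germ \emph{meets} a Zariski open set if its image is not contained in the complement. ``Dense'' refers to the Euclidean topology.

\section{Preliminaries and notation}\label{sec:pre}

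\subsection{Special varieties and the core}\label{sec:special}
Let $X$ be smooth and quasi-projective, and let $\ov X$ be a smooth projective compactification with simple normal crossing boundary $\partial X$. Let $p:X\dashrightarrow Y$ be dominant, and put $d=\dim Y$.

A rational $m$-canonical form $\sigma$ on $Y$ is \emph{$p$-admissible} if
\[
p^*\sigma\in H^0\big(\ov X,\Omega^d_{\ov X}(\log\partial X)^{\otimes m}\big).
\]
This does not depend on $\ov X$ and is unchanged by modifications of $X$. We say that $p$ is \emph{of general type} if, for some $m$, the ratios of $p$-admissible $m$-canonical forms generate a field of transcendence degree $d$.

The variety $X$ is \emph{special} if it has no map of general type with $d>0$. This is Campana's definition by the absence of Bogomolov sheaves, which is equivalent to the one by orbifold bases \cite{Cam11}. A special variety has no dominant morphism to a positive-dimensional variety of log general type.

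\begin{thm}[{Campana \cite[\S10]{Cam11}}]\label{thm:campana}
Let $X$ be a smooth quasi-projective variety.
\begin{enumerate}
\item[(i)] If $X$ is special, so is every connected finite \'etale cover of $X$.
\item[(ii)] There is a fibration $c:X\dashrightarrow C$ of general type, unique up to birational equivalence, whose very general fiber is special on a modification where $c$ is a morphism. Here $C$ may be a point.
\end{enumerate}
\end{thm}

Following \cite{CDY}, write $x\sim y$ if $x$ and $y$ are joined by a finite connected chain of Zariski closures of entire curves. The variety $X$ is \emph{$h$-special} if $\sim$ is Zariski dense in $X\times X$. For smooth varieties this property passes to finite \'etale covers and to modifications \cite{CDY}.

\subsection{Big fundamental groups}
A homomorphism $\varrho$ on $\pi_1(X)$ is \emph{big} if $\pi_1(Z^{\rm norm})$ has infinite image for every positive-dimensional closed subvariety $Z$ not contained in a fixed countable union of proper subvarieties. It is \emph{large} if this holds for all positive-dimensional $Z$. We call $\pi_1(X)$ big if its identity map is big. Bigness passes to finite \'etale covers, to modifications, and to very general fibers of morphisms.

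\begin{thm}\label{thm:JL}
Let $X$ be a special smooth quasi-projective variety.
\begin{enumerate}
\item[(i)] {\rm(Jiang--Li \cite[Theorems 1.1 and 2.2]{JL})} There are a finite \'etale cover $X'\to X$ and a dominant morphism $p:X'\to Q$ to a torus torsor, whose general fiber is connected and has fundamental group with finite image in $\pi_1(X')$.
\item[(ii)] {\rm(\cite[Theorem G]{CDY})} If $X$ has a big reductive representation, then the quasi-Albanese morphism of some finite \'etale cover of $X$ is birational.
\end{enumerate}
\end{thm}

In (i), the image in question is the group $P$ of \cite[Theorem 2.2]{JL}. Its finiteness is the statement from which \cite[Theorem 1.1]{JL} is deduced.

\subsection{Two results of Cadorel, Deng and Yamanoi}
Let $\Sp_{\rm alg}(S)$ be the Zariski closure of the union of the positive-dimensional subvarieties of $S$ which are not of log general type. Let $\Sp_{\rm p}(S)$ be the Zariski closure of the union of the punctured discs in $S$ with an essential singularity. The following is the reduction used in the proof of \cite[Theorem C]{CDY}.

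\begin{thm}[\cite{CDY}]\label{thm:CDY1}
Let $X$ be a smooth quasi-projective variety with a big reductive representation. After a finite \'etale cover and a modification, there is a morphism $(a,b):X\to A\times S^\circ$, generically finite onto its image, with the following properties: $A$ is semi-abelian, $S^\circ$ is smooth, $b$ is dominant, and $\Sp_{\rm alg}(S^\circ)$ and $\Sp_{\rm p}(S^\circ)$ are proper subsets of $S^\circ$.
\end{thm}

Put $\bC_{>1}=\{|z|>1\}$. For holomorphic maps on $\bC_{>1}$ we use the characteristic function $T$, the counting function $N$, and the counting function without multiplicities $\ov N$. The symbol $\|$ means that an estimate holds for $r$ outside a set of finite measure.

Let $V$ be a normal variety with a finite morphism $V\to A\times S$, where $A$ is semi-abelian and $S$ is projective. For $f:\bC_{>1}\to V$, let $T_f$ be the characteristic function of the induced map to $A\times S$. For a semi-abelian subvariety $B\subset A$, write $f\in I_B$ if the induced maps to $A/B$ and to $S$ have characteristic function $O(\log r)+o(T_f(r))\,\|$. A map in $I_{\{0\}}$ has no essential singularity at $\infty$ \cite{CDY}.

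The next statement is the last lemma in the subsection of \cite{CDY} on varieties of maximal quasi-Albanese dimension.

\begin{thm}[\cite{CDY}]\label{thm:CDY2}
Let $V$ and $B$ be as above, and let $D\subset V$ be a reduced Weil divisor. There are a compactification $\ov V$ and a birational morphism $\varphi:W\to\ov V$, with $W$ projective and $\mathbb Q$-factorial, with the following property.

Let $H$ be the reduced divisorial part of $\varphi^{-1}\big(D\cup V_{\rm sing}\cup(\ov V\setminus V)\big)$. Let $Z\subset D$ be Zariski closed of codimension at least two in $V$, let $L$ be a big line bundle on $W$, and let $\varepsilon>0$. Then there are a finite set $\mathcal P$ of semi-abelian subvarieties strictly contained in $B$ and a proper Zariski closed set $\Xi\subset V$ such that every $f\in I_B$ not contained in $\Xi$ either lies in $I_{B'}$ for some $B'\in\mathcal P$, or has a lift $g$ to $W$ with
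\begin{equation}\label{eq:smt}
T_g(r,K_W+H)\le \ov N_f(r,D\setminus Z)+\varepsilon T_g(r,L)+O(\log r)+o(T_g(r))\ \|.
\end{equation}
\end{thm}

\section{Morphisms from special varieties to torus torsors}\label{sec:div}

Let $\pi:Q\to A$ be a torsor under a torus $T$ of dimension $r$, with character lattice $M$. Then $\pi_*\cO_Q=\bigoplus_{\chi\in M}L_\chi$, where the $L_\chi$ are line bundles on $A$ and $L_\chi\otimes L_{\chi'}=L_{\chi+\chi'}$.

Let $p:X\to Q$ be a dominant morphism, and let $X^{\rm sm}\subset X$ be the open set where $p$ is a submersion. The set
\[
Z(p):=Q\setminus p(X^{\rm sm})
\]
is Zariski closed, and $p$ has local sections outside it. We write $\Delta(p)$ for the union of its components of codimension one.

\begin{prop}\label{prop:stab}
Assume that $X$ is special and $\dim Q>0$. Then there are a torus torsor $Q'$ and a principal bundle $q:Q\to Q'$ under a connected commutative algebraic group $G$ of positive dimension, such that $\Delta(p)$ is $G$-invariant.
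\end{prop}

For semi-abelian $Q$ and connected fibers, this is proved in \cite{CDY}. A general torus torsor is not homogeneous under an algebraic group, so we have to construct the group.

\begin{proof}
Write $\Delta=\Delta(p)$. Since $\operatorname{Pic}A\to\operatorname{Pic}Q$ is surjective, $\Delta$ is the divisor of a section of $\pi^*N$, for some line bundle $N$ on $A$. Decompose this section as
\[
F=\sum_{\chi\in\Sigma}F_\chi,\qquad 0\ne F_\chi\in H^0(A,N\otimes L_\chi),
\]
with $\Sigma\subset M$ finite. Let $P$ be the convex hull of $\Sigma$.

If $\dim P<r$, then all $\chi\in\Sigma$ agree on some one-dimensional subtorus $G\subset T$. This subtorus preserves $\Delta$, and we take $Q'=Q/G$. From now on we assume $\dim P=r$.

\medskip\noindent\emph{Step 1. A compactification of $Q$.}
Take a smooth projective toric variety $\ov T$ whose fan refines the normal fan of $P$, and put $\ov Q=Q\times^T\ov T$. Its boundary $\partial Q$ has simple normal crossings. The invariant volume forms of $T$ and $A$ give a nowhere vanishing section $\Omega$ of $K_{\ov Q}+\partial Q$.

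To each maximal cone of the fan corresponds a vertex $v$ of $P$ such that $P-v$ lies in the dual cone. Let $\tau$ be a local generator of $N\otimes L_v$. Then $F/\tau$ is regular on the chart of that cone. On the minimal stratum of the chart, which is a copy of $A$, it restricts to $F_v/\tau\ne0$. Hence the closure $\ov\Delta$ is defined by $F/\tau$ and \emph{contains no stratum of $(\ov Q,\partial Q)$}. For the same reason the rational functions
\begin{equation}\label{eq:fun}
s/F^k,\qquad s\in H^0(A,N^k\otimes L_\chi),\quad \chi\in kP\cap M,
\end{equation}
are regular on $\ov Q\setminus\ov\Delta$.

\medskip\noindent\emph{Step 2. Vanishing of the volume form.}
Choose $\ov X$ so that $p$ extends to a morphism $\bar p:\ov X\to\ov Q$, and put $d=\dim Q$.

\begin{claim}\label{claim:van}
The section $\bar p^*\Omega$ of $\Omega^d_{\ov X}(\log\partial X)$ vanishes along every prime divisor $\Gamma\subset\bar p^{-1}(\ov\Delta)$.
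\end{claim}

If $\Gamma$ meets $X$, then $p(\Gamma\cap X)\subset Z(p)$. So $p$ is nowhere a submersion along $\Gamma$, and the claim follows.

Suppose that $\Gamma\subset\partial X$. By Step 1, $\bar p(\Gamma)$ is a proper subvariety of the smallest stratum containing it; this stratum may be $\ov Q$ itself. So at a general point of $\bar p(\Gamma)$ there are coordinates $t_1,\dots,t_d$ such that $\partial Q=\{t_1\cdots t_l=0\}$, $l<d$, and $t_{l+1}$ vanishes on $\bar p(\Gamma)$. Up to a unit,
\[
\Omega=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_l}{t_l}\wedge dt_{l+1}\wedge\dots\wedge dt_d.
\]
Every factor pulls back to a logarithmic form. If $x$ is a local equation of $\Gamma$, then $\bar p^*t_{l+1}=xh$ with $h$ holomorphic. The logarithmic form $d(xh)=x(h\,dx/x+dh)$ vanishes along $\Gamma$. This proves the claim.

It follows that for any function $\phi$ as in \eqref{eq:fun}, the form $\phi\,\Omega^m$ is $p$-admissible for all large $m$.

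\medskip\noindent\emph{Step 3. The divisor $\Theta=\sum_{\chi\in\Sigma}\dv F_\chi$ on $A$ is not ample.}
Suppose that it is ample. Put $\chi_0=\sum_{\chi\in\Sigma}\chi$, so that $\chi_0/|\Sigma|$ is an interior point of $P$. Let $e_1,\dots,e_r$ be a basis of $M$ and put $e_0=0$. For $l$ large and $k=l|\Sigma|$, the characters $l\chi_0+e_i$ lie in $kP$, and the line bundles
\[
N^k\otimes L_{l\chi_0+e_i}=\cO_A(l\Theta)\otimes L_{e_i}\qquad(0\le i\le r)
\]
are very ample. The ratios of the corresponding functions \eqref{eq:fun} generate $\bC(A)$ and include a non-zero function of each weight $e_i$. So they generate $\bC(Q)$. By Step 2, $p$ is then of general type, which contradicts the specialness of $X$.

\medskip\noindent\emph{Step 4. Construction of $G$.}
As $\Theta$ is effective and not ample, the identity component $B\subset A$ of its stabilizer has positive dimension \cite[\S6]{Mum}. Being connected, $B$ preserves each $\dv F_\chi$. Hence translations by $B$ preserve the isomorphism class of $L_{\chi-\chi'}$ for $\chi,\chi'\in\Sigma$.

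These differences generate a subgroup of finite index in $M$. So for every $\chi\in M$, the homomorphism $B\to\operatorname{Pic}^0A$, $b\mapsto t_b^*L_\chi\otimes L_\chi^{-1}$, has finite image, and is therefore zero.

Let $\widetilde B$ be the group of automorphisms of $Q$ which commute with $T$ and cover a translation by $B$. It is the fiber product over $B$ of the theta groups of $L_{e_1},\dots,L_{e_r}$ \cite[\S23]{Mum}. Thus it is an algebraic group, and an extension of $B$ by $T$.

For $g\in\widetilde B$ and $\chi,\chi'\in\Sigma$, the rational functions $F_\chi/F_{\chi'}$ and $g^*(F_\chi/F_{\chi'})$ have the same weight and the same divisor. Their ratio is a unit on $A$, hence a constant. These constants define a homomorphism $\lambda$ from $\widetilde B$ to a torus. The group $\lambda(\widetilde B)/\lambda(T)$ is affine and is a quotient of $B$, so it is trivial. Hence
\[
G:=(\ker\lambda)^0
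\]
maps onto $B$. Since $G\cap T$ is finite, $G$ is an abelian variety isogenous to $B$. It fixes the function $F/F_{\chi'}$, so it preserves
\[
\Delta=\dv(F/F_{\chi'})+\pi^*\dv F_{\chi'}.
\]

Finally, $G$ acts freely on $Q$. The quotient $Q/(G\cap T)$ is a torsor over $A$ under $T/(G\cap T)$, with a commuting action of $G/(G\cap T)=B$. So it descends to a torus torsor $Q'=Q/G$ over $A/B$.
\end{proof}

\section{Entire curves with local lifts}\label{sec:lift}

\subsection{Three lemmas on interpolation}
The following lemmas are standard in Oka theory. We give the forms that we need.

Let $f$ be a holomorphic map from a neighborhood of a closed disc $K$ to a manifold $M$. By the tubular neighborhood theorem for its graph \cite[Chapter 3]{For}, there are an open disc $K^+\supset K$, a ball $\mathbb B\subset\bC^{\dim M}$ and a holomorphic map
\begin{equation}\label{eq:tube}
\Phi:K^+\times\mathbb B\to M,\qquad \Phi(z,0)=f(z),
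\end{equation}
such that each $\Phi(z,\cdot)$ is an open embedding.

\begin{lem}\label{lem:generic}
Let $X^\circ$ be a non-empty Zariski open subset of a smooth variety $X$, and let $(K,E,k,f)$ be an interpolation problem in $X$. Then $f$ can be perturbed arbitrarily little on $K$, keeping the prescribed jets on $E$, so that its germ at every point of $K\cup E$ meets $X^\circ$.
\end{lem}

\begin{proof}
Near $K$, take $\Phi(z,h(z)t)$, where the non-zero polynomial $h$ vanishes to order $k(e)$ at each $e\in E\cap K$, and $t$ is small and general. Do the same in a chart at each point of $E\setminus K$.
\end{proof}

The next lemma is a form of Tougeron's implicit function theorem.

\begin{lem}\label{lem:hensel}
Let $p:X\to Y$ be a holomorphic map of manifolds. Let $f:(\bC,0)\to X$ be a germ such that $p$ is a submersion at $f(z)$ for small $z\ne0$. Then there is $\nu\ge0$ with the following property.

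For $l\ge1$, every germ $b:(\bC,0)\to Y$ which agrees with $p\circ f$ to order $2\nu+l$ has a lift to $X$ which agrees with $f$ to order $l$. If a sequence of such germs converges to $p\circ f$ uniformly near $0$, then these lifts converge to $f$ uniformly near $0$.
\end{lem}

\begin{proof}
Work in coordinates. Choose a holomorphic matrix $R(z)$ with $dp_{f(z)}R(z)=z^\nu\,\mathrm{Id}$. By Taylor's formula,
\[
p\big(f(z)+z^\nu R(z)u\big)=p(f(z))+z^{2\nu}\Psi_z(u),
\]
where $\Psi_z(u)=u+O(|u|^2)$ is holomorphic near $(z,u)=(0,0)$. By the inverse function theorem, we may take
\[
u(z)=\Psi_z^{-1}\big(z^{-2\nu}(b(z)-p(f(z)))\big).
\]
Both assertions follow from this formula.
\end{proof}

\begin{lem}\label{lem:oka}
Let $G$ be a connected commutative complex Lie group, and let $\mathcal Q\to\bC$ be a principal $G$-bundle. Let $K$, $E$, $k$ be as in Definition \ref{def:runge}. Let $\mathcal Z\subset\mathcal Q$ be a closed analytic subset which has codimension at least two in every fiber over $\bC\setminus E$.

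Then every holomorphic section $s$ near $K\cup E$ is a uniform limit on $K$ of global sections which agree with $s$ to order $k(e)$ at each $e\in E$ and avoid $\mathcal Z$ over $\bC\setminus E$.
\end{lem}

\begin{proof}
Write $G=\bC^d/\Lambda$. The exact sequence $0\to\Lambda\to\cO^d\to\cO(G)\to0$ shows that principal $G$-bundles on contractible Stein manifolds are trivial. So we may view $s$ as a map to $G$. We lift it to a map to $\bC^d$ on a disjoint union of discs containing $K\cup E$.

By the theorems of Runge and Weierstrass, there is an entire map $u:\bC\to\bC^d$ which approximates this lift on $K$ and has the prescribed jets. Let $h$ be an entire function with divisor $\sum_{e\in E}k(e)e$. The map
\[
(\bC\setminus E)\times\bC^d\to\bC\times G,\qquad (z,t)\mapsto\big(z,\ u(z)+h(z)t\bmod\Lambda\big),
\]
is a local biholomorphism. The preimage of $\mathcal Z$ has dimension at most $d-1$, so its projection to $\bC^d$ has measure zero. Take $u+ht$ for a small $t$ outside this projection.
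\end{proof}

\subsection{Proof of Theorem \ref{E}}
We prove a slightly stronger statement, which is suited to induction.

\begin{thm}\label{thm:lift}
Let $p:X\to Q$ be a dominant morphism from a special smooth quasi-projective variety to a torus torsor. Let $X^\circ\subset X$ be a non-empty Zariski open set, and let $(K,E,k,f)$ be an interpolation problem in $X$. Then $(K,E,k,p\circ f)$ has a solution $(b_j)$ such that every germ of every $b_j$ has a lift to $X$ which meets $X^\circ$.
\end{thm}

\begin{proof}
We argue by induction on $\dim Q$. The case of a point is trivial. Assume $\dim Q>0$. Let $q:Q\to Q'$ and $G$ be given by Proposition \ref{prop:stab}, and put $p'=q\circ p$.

\medskip\noindent\emph{Step 1. Preparations.}
Since $\Delta(p)$ is $G$-invariant, it does not dominate $Q'$. The other components of $Z(p)$ have codimension at least two. So there is an effective divisor $\Gamma\subset Q'$ such that
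\begin{equation}\label{eq:codim}
Z(p)\cap q^{-1}(y)\text{ has codimension at least two in }q^{-1}(y)\text{ for all }y\notin\Gamma.
\end{equation}
Choose a non-empty Zariski open set $Q^\circ\subset Q\setminus q^{-1}(\Gamma)$ over which $p$ is smooth and $X^\circ$ is dense in every fiber. Replace $X^\circ$ by $X^\circ\cap p^{-1}(Q^\circ)$.

By Lemma \ref{lem:generic} and a diagonal argument, we may assume that all germs of $f$ meet $X^\circ$. Choose a closed disc $K_1$, with $K$ in its interior, near which $f$ is defined. We choose it so that $\partial K_1$ avoids $E$ and $(p'\circ f)^{-1}(\Gamma)$.

Enlarge $E$ by finitely many points, so that it is non-empty and contains $K_1\cap(p'\circ f)^{-1}(\Gamma)$. Then increase $k$ so that, for every $e\in E$:
\begin{enumerate}
\item[(a)] $k(e)>\ord_e(p'\circ f)^*\Gamma$;
\item[(b)] every germ which agrees with $p\circ f$ to order $k(e)$ at $e$ has a lift to $X$ meeting $X^\circ$.
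\end{enumerate}
Condition (b) can be achieved by Lemma \ref{lem:hensel}, because a germ which agrees with $f$ to high enough order meets $X^\circ$.

\medskip\noindent\emph{Step 2. The curve in $Q'$.}
Apply the induction hypothesis to $p'$, $X^\circ$ and $(K_1,E,k,f)$. We get a solution $b_j':\bC\to Q'$ all of whose germs have lifts to $X$ meeting $X^\circ$.

For large $j$, the divisors $(b_j')^*\Gamma$ and $(p'\circ f)^*\Gamma$ have the same degree in $K_1$, by Hurwitz's theorem. By (a), they agree at the points of $E$. Hence $K_1\cap(b'_j)^{-1}(\Gamma)\subset E$. The set
\[
E_j:=E\cup(b_j')^{-1}(\Gamma)
\]
is closed and discrete, and $E_j\setminus E$ is disjoint from $K_1$.

\medskip\noindent\emph{Step 3. A lift $s_j$ of $b_j'$ to $Q$ near $K\cup E_j$.}
Apply \eqref{eq:tube} to $p'\circ f$, with $K^+\subset K_1$. The pull-back of the $G$-bundle $q$ to $K^+\times\mathbb B$ is trivial. In a trivialization, write $p\circ f=(p'\circ f,\gamma)$ with $\gamma:K^+\to G$. For large $j$, put $s_j=(b_j',\gamma)$ on $K^+$. Do the same in a local trivialization near each point of $E\setminus K^+$. Then $s_j$ converges to $p\circ f$ on $K$, and agrees with it to order $k(e)$ at each $e\in E$.

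At a point $e\in E_j\setminus E$, choose a germ $f_{j,e}$ in $X$ which lifts $b'_j$ and meets $X^\circ$. Put $s_j=p\circ f_{j,e}$ near $e$. Choose $k_j(e)$ so that (b) holds with $f_{j,e}$ in place of $f$. Put $k_j=k$ on $E$.

\medskip\noindent\emph{Step 4. The curve in $Q$.}
By \eqref{eq:codim}, Lemma \ref{lem:oka} applies to the bundle $(b_j')^*Q$, the preimage of $Z(p)$, and the data $K$, $E_j$, $k_j$, $s_j$. We obtain $b_j:\bC\to Q$ such that:
\begin{itemize}
\item $b_j$ is within $1/j$ of $s_j$ on $K$;
\item $b_j$ agrees with $s_j$ to order $k_j(e)$ at each $e\in E_j$;
\item $b_j(\bC\setminus E_j)\subset p(X^{\rm sm})$.
\end{itemize}
In particular $(b_j)$ solves $(K,E,k,p\circ f)$.

At the points of $E_j$, the required lifts exist by the choice of $k_j$. As $E_j$ is non-empty, it follows that $b_j$ meets $Q^\circ$. So $b_j^{-1}(Q^\circ)$ has discrete complement.

Let $z\notin E_j$, and take $x\in X^{\rm sm}$ over $b_j(z)$. Near $x$, the map $p$ is a projection $U\times U'\to U$. Choose a small disc around $z$ which $b_j$ maps to $U$, and a point $z_1$ in it with $b_j(z_1)\in Q^\circ$. There is $u\in U'$ with $(b_j(z_1),u)\in X^\circ$. Then $\zeta\mapsto(b_j(\zeta),u)$ is a lift on this disc, and its germ at $z$ meets $X^\circ$.
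\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

\begin{thm}[=Theorem \ref{A}]\label{thm:runge}
A special smooth quasi-projective variety $X$ with big fundamental group has the Runge property.
\end{thm}

\begin{proof}
\emph{Step 1. We may assume that there is a birational morphism $p:X\to Q$ to a torus torsor.}
An interpolation problem lifts to any finite \'etale cover, since $K\cup E$ has a basis of neighborhoods with simply connected components. Solutions project to solutions. So we may replace $X$ by the cover in Theorem \ref{thm:JL}(i), which is special by Theorem \ref{thm:campana}(i).

By bigness, the general fiber of $p$ is a point. Hence $p$ is birational. If $X$ has a big reductive representation, we use Theorem \ref{thm:JL}(ii) instead.

\medskip\noindent\emph{Step 2. The local lifts glue.}
Choose a non-empty Zariski open set $Q^\circ\subset Q$ over which $p$ is an isomorphism, and put $X^\circ=p^{-1}(Q^\circ)$. Let $(K,E,k,f)$ be an interpolation problem in $X$. By Lemma \ref{lem:generic}, we may assume that all germs of $f$ meet $X^\circ$. After enlarging $K$ slightly, and $E$ by finitely many points, we may also assume that $f(\partial K)\subset X^\circ$ and $f(K\setminus E)\subset X^\circ$.

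For $e\in E$, let $\nu(e)$ be the integer of Lemma \ref{lem:hensel} for the germ of $f$ at $e$. Apply Theorem \ref{thm:lift} with the orders $2\nu(e)+k(e)$. We get entire curves $b_j$ in $Q$ which meet $Q^\circ$ and lift to $X$ near every point. Any local lift equals $p^{-1}\circ b_j$ outside a discrete set. So the local lifts glue to holomorphic maps $f_j:\bC\to X$.

By this uniqueness and Lemma \ref{lem:hensel}, $f_j$ agrees with $f$ to order $k(e)$ at each $e\in E$. The same lemma shows that $f_j\to f$ uniformly near each of the finitely many points of $E\cap\operatorname{int}K$. On the rest of $K$, convergence follows from $f_j=p^{-1}\circ b_j$.
\end{proof}

The other assertions of Theorem \ref{A} follow by taking $E$ to be the positive integers and prescribing arbitrary values there.

\begin{proof}[Proof of Corollary \ref{B}]
Pass to a modification on which the core $c$ is a morphism. If $\dim C=\dim X$, then $c$-admissible forms are logarithmic pluricanonical forms, and $X$ is of log general type. So a very general fiber $F$ of $c$ has positive dimension. It is special and has big fundamental group. By Theorem \ref{A}, each point of $F$ lies on an entire curve which is dense in $F$.

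For the last assertion, recall that a pseudo Picard hyperbolic variety is pseudo Brody hyperbolic.
\end{proof}

\section{Hyperbolicity of the core}\label{sec:core}

In this section $X$ has a big reductive representation, and $c:X\dashrightarrow C$ is its core. Let $\widehat X\to X$ be the composite of a finite \'etale cover and a modification, chosen as in Theorem \ref{thm:CDY1}. Let $S$ be a projective compactification of $S^\circ$.

Let $\hat c:\widehat X\to\widehat C$ be the fibration defined by the algebraic closure of $\bC(C)$ in $\bC(\widehat X)$. After a further modification, it is a morphism. It is of general type, since admissible forms pull back to admissible forms. Its very general fibers are special by Theorem \ref{thm:campana}(i).

\subsection{A model of the core}

\begin{lem}\label{lem:model}
There are a semi-abelian variety $A'$, a normal variety $V$ with a finite morphism $V\to A'\times S$, and a morphism $p:\widehat X\to V$ over $S$ which is birationally equivalent to $\hat c$.
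\end{lem}

\begin{proof}
Let $F$ be a very general fiber of $\hat c$. Since $b$ is dominant, $b(F)\not\subset\Sp_{\rm alg}(S^\circ)$. As $F$ is special, $b(F)$ is a point.

The quotient of $\ov{a(F)}\subset A$ by its stabilizer is of log general type \cite[\S5.6]{NW}, so it is a point too. Thus $\ov{a(F)}$ is a translate of a semi-abelian subvariety $B_F$. As $(a,b)$ is generically finite onto its image, $\dim B_F=\dim F$.

There are only countably many semi-abelian subvarieties of $A$. So one of them, $B_0$, equals $B_F$ for a Zariski dense set of fibers. Put $A'=A/B_0$. The induced morphism $h:\widehat X\to A'\times S$ is then constant on the general fiber of $\hat c$. Moreover,
\[
\dim h(\widehat X)\ge\dim X-\dim B_0=\dim\widehat C.
\]
Hence $\bC(\widehat C)$ is a finite extension of the function field of $\ov{h(\widehat X)}$. Let $V$ be the normalization of $\ov{h(\widehat X)}$ in $\bC(\widehat C)$. Since $\widehat X$ is normal, $h$ factors through $V$.
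\end{proof}

For a prime divisor $P\subset V$, let $m(P)$ be the least multiplicity in $p^*P$ of a prime divisor of $\widehat X$ dominating $P$. Put $m(P)=\infty$ if there is no such divisor. Let $D_1,\dots,D_s$ be the finitely many prime divisors with $m_i:=m(D_i)\ge2$, and put $D=\sum D_i$. We use the convention $1/\infty=0$.

\begin{lem}\label{lem:big}
Let $\varphi:W\to\ov V$ and $H$ be as in Theorem \ref{thm:CDY2}, and let $D_i'\subset W$ be the strict transform of $D_i$. Then
\[
\Lambda:=K_W+H-\sum_i\frac1{m_i}D_i'
\]
is big.
\end{lem}

\begin{proof}
Since $p$ is of general type, it is enough to show that every $p$-admissible $m$-canonical form $\sigma$ is a section of $m\Lambda$, for $m$ sufficiently divisible.

Let $P\subset W$ be a prime divisor. On a suitable compactification of a modification of $\widehat X$, choose a prime divisor $\Gamma$ dominating $P$, with multiplicity $e$. Near general points of $P$ and $\Gamma$, choose coordinates $(t,y_2,\dots,y_d)$ with $P=\{t=0\}$, and a local equation $x$ of $\Gamma$ with $t=x^e$. Write
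\[
\sigma=(\text{unit})\cdot t^\alpha\Big(\frac{dt}{t}\wedge dy_2\wedge\dots\wedge dy_d\Big)^m.
\]
The forms $dx,dy_2,\dots,dy_d$ are independent at a general point of $\Gamma$. Since $p^*\sigma$ is logarithmic, we get $\alpha\ge0$. If $\Gamma$ is not a boundary divisor, then $p^*\sigma$ is holomorphic along it, and we get $e\alpha\ge m$.

Thus $\sigma$ has a pole of order at most $m$ along every prime divisor of $W$. Along the strict transform of a prime divisor $P$ of $V$, its pole has order at most $m(1-1/m(P))$. In particular, $\sigma$ is holomorphic on $V_{\rm reg}\setminus D$. So it has no pole along a prime divisor of $W$ which is not contained in $H$. These three bounds say that $\sigma$ is a section of $m\Lambda$.
\end{proof}

\subsection{A big Picard theorem for the core}

\begin{thm}\label{thm:picard}
There is a proper Zariski closed set $\Xi_V\subset V$ with the following property. If $f:\bC_{>1}\to\widehat X$ is holomorphic and $p\circ f$ is not contained in $\Xi_V$, then $p\circ f$ has no essential singularity at $\infty$.
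\end{thm}

\begin{proof}
We may assume $\dim V>0$. If $b\circ f$ is not contained in $\Sp_{\rm p}(S^\circ)$, then its characteristic function is $O(\log r)$, so $p\circ f\in I_{A'}$. As $V$ dominates $S$, it suffices to prove the following claim for $B=A'$.

\begin{claim}
For every semi-abelian subvariety $B\subset A'$ there is a proper Zariski closed set $\Xi_B\subset V$ such that $p\circ f$ has no essential singularity whenever it lies in $I_B$ and is not contained in $\Xi_B$.
\end{claim}

We use induction on $\dim B$. The case $B=\{0\}$ was recalled before Theorem \ref{thm:CDY2}. For $\dim B>0$, let $\varphi:W\to\ov V$ be given by that theorem for $B$ and $D$.

\medskip\noindent\emph{Step 1. Choice of the data.}
Let $Z_0\subset V$ be the union of the following Zariski closed sets, all of codimension at least two:
\begin{itemize}
\item the singular locus of $V$;
\item the set over which $\varphi$ is not an isomorphism;
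\item the closures of the images of the finitely many prime divisors of $\widehat X$ whose image has codimension at least two.
\end{itemize}
Put $Z=Z_0\cap D$. Let $L$ be an ample line bundle on $W$. By Lemma \ref{lem:big}, we have $l\Lambda\sim L+R$ for some integer $l>0$ and some effective Cartier divisor $R$.

Apply Theorem \ref{thm:CDY2} with $\varepsilon=1/(2l)$ to get $\mathcal P$ and $\Xi$. Put
\[
\Xi_B=\Xi\cup D\cup Z_0\cup\big(V\cap\varphi(R)\big)\cup\bigcup_{B'\in\mathcal P}\Xi_{B'}.
\]
Suppose that $p\circ f\in I_B$ is not contained in $\Xi_B$, and let $g$ be its lift to $W$. By the induction hypothesis, we may assume that \eqref{eq:smt} holds for $p\circ f$.

\medskip\noindent\emph{Step 2. Estimate of the counting function.}
Over $V\setminus Z_0$, the divisor $D_i$ is Cartier, and every component of $p^*D_i$ dominates $D_i$. So each component has multiplicity at least $m_i$. Since $\widehat X$ is smooth, we have $\ord_z g^*D_i'\ge m_i$ at every point $z$ with $p(f(z))\in D_i\setminus Z$. If $m_i=\infty$, there is no such point. By the First Main Theorem,
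\[
\ov N_{p\circ f}(r,D\setminus Z)\le\sum_i\frac1{m_i}N_g(r,D_i')\le\sum_i\frac1{m_i}T_g(r,D_i')+O(\log r).
\]
We substitute this in \eqref{eq:smt}. As $g$ is not contained in $R$, we obtain
\[
\frac1lT_g(r,L)\le T_g(r,\Lambda)+O(\log r)\le\frac1{2l}T_g(r,L)+O(\log r)+o(T_g(r))\ \|.
\]
Hence $T_g(r,L)=O(\log r)\,\|$. Therefore $p\circ f\in I_{\{0\}}$, which proves the claim.
\end{proof}

If $f:\bC\to\widehat X$ is an entire curve and $p\circ f$ is not constant, then $p\circ f\circ\exp$ has an essential singularity at $\infty$. So Theorem \ref{thm:picard} gives
\begin{equation}\label{eq:brody}
p\circ f\ \text{is constant, or}\ \ p(f(\bC))\subset\Xi_V.
\end{equation}

\subsection{Proofs of Theorem \ref{C} and Corollary \ref{D}}

\begin{proof}[Proof of Theorem \ref{C}]
(i) Enlarge $\Xi_V$ so that the rational map $V\dashrightarrow C$ is defined outside it. Let $\Xi\subset X$ be a proper Zariski closed set which contains the indeterminacy locus of $c$, the image of $p^{-1}(\Xi_V)$, and the image of the exceptional locus of the modification.

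Let $f:\bD^*\to X$ be a holomorphic map not contained in $\Xi$. For some $e\ge1$, the map $z\mapsto f(z^{-e})$ lifts to $\hat f:\bC_{>1}\to\widehat X$. By Theorem \ref{thm:picard}, $p\circ\hat f$ has no essential singularity. The same then holds for $z\mapsto c(f(z^{-e}))$, and hence for $c\circ f$. The assertion on entire curves follows as in \eqref{eq:brody}.

(ii) Let $F$ be a very general fiber. It is special, and the restriction of $\varrho$ to $\pi_1(F)$ is big. This restriction is also reductive, because the image of $\pi_1(F)$ is a normal subgroup of $\pi_1(X)$. So Theorem \ref{thm:runge} applies, and its proof uses only part (ii) of Theorem \ref{thm:JL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The implication (a)$\Rightarrow$(b) is Theorem \ref{thm:runge}. The implications (b)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(e) are immediate.

Assume (e). Then $\widehat X$ is $h$-special. Let $x\in\widehat X$ be a point with $p(x)\notin\Xi_V$. By \eqref{eq:brody}, if the Zariski closure of an entire curve meets the fiber of $p$ through $x$, then it lies in that fiber. So $x\sim y$ implies $p(x)=p(y)$. Since $\sim$ is Zariski dense, $V$ is a point. Hence $C$ is a point and $X$ is special.

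Specialness is an algebraic property, and every conjugate of $X$ has a big reductive representation \cite{CDY}. This gives the assertion on conjugates.

Finally, suppose that $\varrho$ is large. Let $Y\subset X$ be a closed subvariety with desingularization $Y'$. The pull-back of $\varrho$ to $Y'$ is big, and it is reductive by \cite{Moc}. A Zariski dense entire curve in $Y$ lifts to $Y'$. We conclude by applying (a)$\Leftrightarrow$(d) to $Y'$.
\end{proof}

\section{An example}

We iterate the surface example of \cite{CDY} to show that the induction in Theorem \ref{thm:lift} can take $\dim X$ steps.

\begin{example}\label{ex}
Let $A=C_1\times\dots\times C_n$ be a product of elliptic curves $C_i=\bC/\Lambda_i$, with $n\ge2$. Fix non-zero points $c_i\in C_i$. For $1\le i<n$, blow up $\{x_i=0,\ x_{i+1}=c_{i+1}\}$ and remove the strict transform of $\{x_i=0\}$. Consecutive centers are disjoint, and the others involve different coordinates. So we obtain a smooth variety $X$ with a birational morphism to $A$, and $X$ has a big reductive representation.

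By the ramification formula, the logarithmic canonical divisor of $X$ is the pull-back of $\sum_{i<n}\{x_i=0\}$. Hence $\bar\kappa(X)=n-1$.

Given entire functions $u_1,\dots,u_n$, define
\[
x_1=u_1\bmod\Lambda_1,\qquad x_{i+1}=c_{i+1}+h_iu_{i+1}\bmod\Lambda_{i+1},
\]
where $h_i$ is an entire function with divisor $x_i^*(0)$. This curve lifts to $X$. Choosing the $u_i$ successively by interpolation, we can make it dense. So $X$ is special, by Corollary \ref{D}.

For the projection $p_j:X\to C_1\times\dots\times C_j$, we have $\Delta(p_j)=\bigcup_{i<j}\{x_i=0\}$. Its stabilizer is $C_j$. Thus each application of Proposition \ref{prop:stab} removes exactly one factor.
\end{example}

\end{document}
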